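\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb R}
\newcommand{\ii}{{\rm i}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\pp}{\mathfrak p}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title[Inverse scattering for Maxwell's equations]{Inverse scattering for Maxwell's equations with H\"older continuous coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scattering of time-harmonic electromagnetic waves by a three-dimensional isotropic medium whose permittivity and permeability are only H\"older continuous of exponent $\alpha$. The coefficients may be complex valued and need not be close to constants. Two results are obtained. First, for $\alpha>1/2$, Maxwell's equations have the unique continuation property and the direct scattering problem is well-posed. Second, for $\alpha>5/6$, the far-field pattern at a single frequency determines both coefficients. So do the Cauchy data on a bounded Lipschitz domain, given the boundary values of the coefficients. This takes the electromagnetic inverse problem below the Lipschitz threshold. The proof rests on a Born series whose terms are estimated after averaging over a band of complex frequencies.
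\end{abstract}

\maketitle

\section{Introduction}

Electromagnetic waves are a principal tool for probing the interior of a body in radar, medical imaging and geophysics \cite{CK13}. The basic mathematical question is whether measurements made outside the body determine its material parameters. Many media, including the usual models of random media, are continuous but nowhere differentiable. The existing uniqueness theory for Maxwell's equations does not apply to them.

In this paper, we consider the system
\begin{equation}\label{eq:model}
\nabla\times E=\ii\omega\mu H,\qquad \nabla\times H=-\ii\omega\varepsilon E\quad\text{in }\R^3,
\end{equation}
where the frequency $\omega>0$ is fixed, $\mu$ is the permeability, and $\varepsilon$ is the permittivity, whose imaginary part accounts for the conductivity. Solutions $U=(E,H)\in L^2_{loc}(\R^3)^6$ are understood in the distribution sense. In the scattering problem, $U=U^i+U^s$. The incident field $U^i$ is an entire solution, that is, a solution of \eqref{eq:model} with $\varepsilon=\mu=1$, and the scattered field obeys the Silver--M\"uller condition
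\begin{equation}\label{eq:radiation}
\lim_{|x|\to\infty}\big(H^s\times x-|x|E^s\big)=0
\end{equation}
uniformly in $\hat x=x/|x|$. For the plane wave $U^i=(\mathbf p,\mathbf d\times\mathbf p)e^{\ii\omega\mathbf d\cdot x}$ with $\mathbf d\in\mathbb S^2$ and $\mathbf p\cdot\mathbf d=0$, the far-field pattern is defined by
\[
E^s(x)=|x|^{-1}e^{\ii\omega|x|}E^\infty(\hat x,\mathbf d,\mathbf p)+O(|x|^{-2}).
\]

\begin{assumption}\label{as}
The functions $\varepsilon$ and $\mu$ belong to $C^{0,\alpha}(\R^3)$ with $\alpha\in(0,1)$, are equal to one outside a bounded set, and have positive real parts and nonnegative imaginary parts.
\end{assumption}

The direct problem is to solve \eqref{eq:model}--\eqref{eq:radiation}, and the inverse problem is to determine $\varepsilon$ and $\mu$ from $E^\infty$. Both are usually treated by reducing \eqref{eq:model} to a Schr\"odinger system whose potential contains second derivatives of the coefficients. Under Assumption \ref{as}, this potential has order below $-1$, and it involves products of derivatives that are not even defined.

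Uniqueness for the inverse problem with regular coefficients was proved by Colton and P\"aiv\"arinta \cite{CP92} for constant $\mu$, and by Ola, P\"aiv\"arinta and Somersalo \cite{OPS93} in general. The reduction to a Schr\"odinger system is due to Ola and Somersalo \cite{OS96}. The regularity was lowered to $C^1$ by Caro and Zhou \cite{CZ14} and to Lipschitz by Pichler \cite{P18}. Unique continuation, on which the direct problem depends, is known for Lipschitz coefficients \cite{NW12} and can fail for anisotropic H\"older coefficients \cite{D12}. We know of no earlier result on either problem for general isotropic H\"older media.

More is known about the scalar conductivity equation. Following Sylvester and Uhlmann \cite{SU87}, uniqueness was obtained for $C^1$ and Lipschitz conductivities in \cite{HT13,CR16} and for $W^{1,n}$ conductivities in \cite{H15,CJLT26}, while a counterexample with bounded measurable conductivities is given in \cite{O26}. The Lipschitz class was conjectured to be sharp on the H\"older scale; see \cite{CGR24}. The recent preprint \cite{H26}, which is the closest work to ours, shows otherwise. It proves uniqueness in three dimensions for real conductivities in $C^{0,\alpha}$ with $\alpha>(37-2\sqrt{134})/17\approx0.8146$, and strong unique continuation for scalar conductivities in $C^{0,1/2}$. These statements concern one real coefficient at zero frequency. They do not cover \eqref{eq:model}, and we do not use them.

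Our presentation follows, and our strategy resembles, the work of Li and Wang \cite{LW22} on biharmonic waves with a rough random potential, which builds on \cite{LPS08}. They obtain unique continuation by an exponential conjugation that tolerates a distributional potential, and deduce well-posedness from the Fredholm alternative. They then split the Born series into three parts. The first term carries the unknown. The second is controlled only after averaging over a frequency band and applying Parseval's identity. The residual is handled by operator norms. Here $\omega$ is fixed and nothing is random, so we average over the complex frequency of the Faddeev fundamental solution instead. Averages of this kind were introduced in \cite{HT13} and developed in \cite{H15}, and the use of mollified coefficients goes back to \cite{PPU03}.

Two further ingredients are needed. An averaged Hilbert--Schmidt estimate shows that the \emph{square} of the Born operator is small for most complex frequencies, although the available bound for the operator itself is large. Moreover, the second Born term need not stay bounded in the high frequency limit. We therefore first use finite complex frequencies to show that two media with the same data differ by a function that is smoother than either of them. Only then do we pass to the limit. The main result is the following.

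\begin{theorem}\label{tm:main}
Let $(\varepsilon_j,\mu_j)$, $j=1,2$, satisfy Assumption \ref{as} with $\alpha>5/6$, and let $\omega>0$. Suppose that one of the following conditions holds.
\begin{itemize}
\item[(i)] $E_1^\infty(\hat x,\mathbf d,\mathbf p)=E_2^\infty(\hat x,\mathbf d,\mathbf p)$ for all $\hat x,\mathbf d\in\mathbb S^2$ and all $\mathbf p\perp\mathbf d$.
\item[(ii)] The two media agree outside a bounded Lipschitz domain $\Omega$ and have the same set of Cauchy data $(n\times E,n\times H)|_{\partial\Omega}$, where $(E,H)\in H({\rm curl},\Omega)^2$ ranges over the solutions of \eqref{eq:model} in $\Omega$ and $n$ is the unit normal.
\end{itemize}
Then $\varepsilon_1=\varepsilon_2$ and $\mu_1=\mu_2$.
\end{theorem}

Coefficients given in $C^{0,\alpha}(\overline\Omega)$ with the same boundary values can be extended so that they agree outside $\Omega$. Thus (ii) covers the inverse boundary value problem with known boundary values.

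Throughout, we write
\[
\theta=1-\alpha,\qquad \varepsilon=e^{2a},\qquad\mu=e^{2b},
\]
where $a,b\in C^{0,\alpha}$ have compact support. We fix a ball $B$ containing the $2$-neighborhood of these supports, and of $\Omega$ in case (ii). The dot product is bilinear, $\hat u(\xi)=\int e^{-\ii x\cdot\xi}u\,dx$, and $\|\cdot\|$ is the $L^2$ norm or the corresponding operator norm. The parameter $T$ is always large. The notation $\lesssim$ hides a constant which may depend on the media and on $\omega$, and $\lessapprox$ also hides a fixed power of $\log T$.

Section \ref{sec:pre} collects the integral operators, a second order system and the averaging estimates. Unique continuation is proved in Section \ref{sec:ucp}. Section \ref{sec:LS} treats the direct problem and the Born series, and Section \ref{sec:inv} the inverse problem. Section \ref{sec:con} contains closing remarks.

\section{Preliminaries}\label{sec:pre}

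\subsection{Fundamental solutions and integral operators}

Let $L=-\Delta-\omega^2$. For a compactly supported source $J=(J_1,J_2)$, put
\[
\mathcal MJ=\big((\omega^2+\nabla\nabla\cdot)J_1+\ii\omega\nabla\times J_2,\ (\omega^2+\nabla\nabla\cdot)J_2-\ii\omega\nabla\times J_1\big).
\]
If $\Phi$ is any fundamental solution of $L$, then $(E,H)=\Phi*\mathcal MJ$ satisfies
\begin{equation}\label{eq:source}
\nabla\times E=\ii\omega(H+J_2),\qquad\nabla\times H=-\ii\omega(E+J_1).
\end{equation}
Define
\[
\mathcal K_\Phi U=\Phi*\mathcal M\big((\varepsilon-1)E,(\mu-1)H\big).
\]
If $U^i$ is entire, a solution of $U=U^i+\mathcal K_\Phi U$ in $L^2(B)^6$ extends by the same formula to a solution of \eqref{eq:model}.

\begin{lemma}\label{lm:fred}
The operator $I-\mathcal K_\Phi$ is Fredholm of index zero on $L^2(B)^6$.
\end{lemma}

\begin{proof}
By elliptic regularity, convolution with $\Phi$ maps $L^2(B)$ into $H^2_{loc}$, and convolution with $\Phi-(4\pi|x|)^{-1}$ maps it into $H^4_{loc}$. Modulo compact operators, $I-\mathcal K_\Phi$ is therefore diagonal with entries $I+\Pi(\varepsilon-1)$ and $I+\Pi(\mu-1)$, where $\Pi$ is the orthogonal projection of $L^2(\R^3)^3$ onto the gradient fields. The operator $I+\Pi(\varepsilon-1)$ is triangular with respect to ${\rm ran}\,\Pi\oplus\ker\Pi$, with diagonal entries $\Pi\varepsilon\Pi$ and $I$. Since $\Re\varepsilon$ is bounded below, it is invertible on $L^2(\R^3)^3$. It is then invertible on $L^2(B)^3$, because $\varepsilon-1$ is supported in $B$. The same holds for $\mu$.
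\end{proof}

We use two fundamental solutions. One is $\Phi_0=e^{\ii\omega|x|}/(4\pi|x|)$. The other is the Faddeev solution
\[
\Phi_\rho=e^{\rho\cdot x}\mathcal F^{-1}(1/p_\rho),\qquad p_\rho(\xi)=|\xi|^2-|\rho|^2-\omega^2-2\ii\rho\cdot\xi,
\]
where $\rho\in\R^3$ and $T\le|\rho|\le2T$. The zero set of $p_\rho$ is the circle
\[
\Sigma_\rho=\{\xi:\ \xi\cdot\rho=0,\ |\xi|^2=|\rho|^2+\omega^2\}.
\]
If $d_\rho(\xi)$ denotes the distance from $\xi$ to $\Sigma_\rho$, then
\begin{equation}\label{eq:p}
|p_\rho(\xi)|\asymp(T+|\xi|)\,d_\rho(\xi).
\end{equation}
In particular, $1/p_\rho$ is locally integrable.

\subsection{A second order system}

Fix a real even function $\phi\in C_0^\infty(\{|x|<1\})$ with integral one. For a compactly supported $c\in C^{0,\alpha}$, set
\[
c^\flat=T^3\phi(T\cdot)*c,\qquad c^\sharp=c-c^\flat,\qquad\beta_c=e^{2c^\sharp}-1,\qquad\nabla_c^\pm=\nabla\pm\nabla c^\flat.
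\]
We have the standard bounds
\begin{gather}
T\|c^\sharp\|_\infty+T\|\beta_c\|_\infty+\|\nabla c^\flat\|_\infty+T^{-1}\|\nabla^2c^\flat\|_\infty\lesssim T^\theta,\label{eq:moll}\\
\int_{M\le|\eta|\le2M}|\hat c|^2d\eta\lesssim M^{-2\alpha}\quad(M\ge1),\qquad|1-\hat\phi(\eta)|\lesssim\min(1,|\eta|^2).\label{eq:dyadic}
\end{gather}
For a vector field $u$, define
\[
\LL_cu=\big(\nabla c^\flat\cdot\nabla c^\flat+\Delta c^\flat-2\nabla^2c^\flat\big)u-\nabla_c^-\nabla_c^+\cdot(\beta_cu).
\]
Its part which is linear in $c$ is
\[
\LL_c^{(1)}u=(\Delta c^\flat-2\nabla^2c^\flat)u-2\nabla\nabla\cdot(c^\sharp u),
\]
and the product rule gives
\begin{align}\label{eq:Lc}
\LL_cu=\LL_c^{(1)}u&+(\nabla c^\flat\cdot\nabla c^\flat)u-\nabla\nabla\cdot\big((\beta_c-2c^\sharp)u\big)-\nabla(\beta_c\nabla c^\flat\cdot u)\notag\\
&+\sum_j\partial_j(\beta_cu_j\nabla c^\flat)-\beta_c(\nabla^2c^\flat)u+\beta_c(\nabla c^\flat\cdot u)\nabla c^\flat.
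\end{align}

\begin{lemma}\label{lm:identity}
If $E\in L^2_{loc}(\R^3)^3$ and $u=e^{c^\flat}E$, then
\[
-\Delta u+\LL_cu=\nabla_c^+\times\big(e^{c^\flat}\nabla\times E\big)-\nabla_c^-\big(e^{-c^\flat}\nabla\cdot(e^{2c}E)\big).
\]
\end{lemma}

\begin{proof}
The components of $\nabla_c^\pm$ satisfy $[\partial_j^+,\partial_l^-]=-2\partial_j\partial_lc^\flat$ and $\sum_j\partial_j^+\partial_j^-=\Delta-\Delta c^\flat-\nabla c^\flat\cdot\nabla c^\flat$. Hence
\[
\nabla_c^+\times(\nabla_c^-\times u)-\nabla_c^-(\nabla_c^+\cdot u)=-\Delta u+\big(\nabla c^\flat\cdot\nabla c^\flat+\Delta c^\flat-2\nabla^2c^\flat\big)u.
\]
It remains to insert $\nabla_c^-\times u=e^{c^\flat}\nabla\times E$ and $\nabla_c^+\cdot((1+\beta_c)u)=e^{-c^\flat}\nabla\cdot(e^{2c}E)$.
\end{proof}

Let $U$ solve \eqref{eq:model}, and put
\[
Y=(\mathcal E,\mathcal H)=(e^{a^\flat}E,e^{b^\flat}H),\qquad\kappa=\omega e^{a^\flat+b^\flat}.
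\]
Then $\nabla\cdot(\varepsilon E)=0$, $\nabla_a^-\times\mathcal E=\ii\kappa(1+\beta_b)\mathcal H$ and $\nabla_b^-\times\mathcal H=-\ii\kappa(1+\beta_a)\mathcal E$. The last equation implies
\[
\nabla_a^+\times(\ii\kappa\mathcal H)=\kappa^2(1+\beta_a)\mathcal E+2\ii\nabla\kappa\times\mathcal H.
\]
By Lemma \ref{lm:identity},
\begin{equation}\label{eq:E}
L\mathcal E+\LL_a\mathcal E+\big(\omega^2-\kappa^2(1+\beta_a)\big)\mathcal E-2\ii\nabla\kappa\times\mathcal H-\ii\nabla_a^+\times(\kappa\beta_b\mathcal H)=0.
\end{equation}
System \eqref{eq:model} is invariant under
\begin{equation}\label{eq:sym}
(E,H,\varepsilon,\mu)\mapsto(H,-E,\mu,\varepsilon),
\end{equation}
which turns \eqref{eq:E} into an equation for $\mathcal H$. Together, the two equations read
\begin{equation}\label{eq:system}
LY+\mathcal D(\partial)(AY)=0,\qquad\mathcal D(\partial)F=\sum_{|\gamma|\le2}T^{2-|\gamma|}\partial^\gamma F_\gamma,
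\end{equation}
where $A=(A_\gamma)$ is a column of $6\times6$ matrix functions supported in $B$. We write $A=A'+A''$, where $A'$ corresponds to ${\rm diag}(\LL_a^{(1)},\LL_b^{(1)})$. Inspection of \eqref{eq:moll}--\eqref{eq:E} shows that
\begin{equation}\label{eq:A}
\begin{gathered}
\|A'\|_\infty\lesssim T^{-\alpha},\qquad\|A''\|_\infty\lesssim T^{-2\alpha},\\
|\widehat{A'}(\eta)|\lesssim\min(1,|\eta|/T)^2\big(|\hat a(\eta)|+|\hat b(\eta)|\big).
\end{gathered}
\end{equation}

\subsection{Averages over the complex frequency}

Let $\E$ and $\PP$ refer to the choice of $\rho$ with $|\rho|$ uniform in $[T,2T]$ and $\hat\rho=\rho/|\rho|$ independent and uniform on $\mathbb S^2$. For $k\in\R^3$ with $0<|k|\le2T^{1/2}$, let $\E_k$ and $\PP_k$ refer to the same choice with $\hat\rho$ uniform on the great circle orthogonal to $k$. Averaging $\E_k$ over $\hat k=k/|k|\in\mathbb S^2$ gives $\E$.

For $\rho\perp k$, define
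\[
\nu=\big(|\rho|^2+\omega^2-|k|^2/4\big)^{1/2}\,\hat k\times\hat\rho,\qquad\xi_\pm=\nu\pm k/2\in\Sigma_\rho,
\]
and
\[
\pp(\eta)=\pp_{k,\rho}(\eta)=p_\rho(\xi_-+\eta)=\eta\cdot(\eta-k)+2(\nu-\ii\rho)\cdot\eta.
\]
Note that
\begin{equation}\label{eq:flip}
p_\rho(\xi_+-\eta)=\pp_{k,\rho}(k-\eta)=\pp_{k,-\rho}(\eta),
\end{equation}
and that $\PP_k$ is invariant under $\rho\mapsto-\rho$. Let $\eta^\perp$ be the component of $\eta$ orthogonal to $k$, and set
\[
P(\eta)=|\eta||\eta-k|+T|\eta^\perp|,\qquad w(\xi)=\frac{T}{1+d_\rho(\xi)}\mathbf 1_{\{d_\rho(\xi)\le T\}}.
\]

\begin{lemma}\label{lm:prob}
For $\eta\notin\{0,k\}$ and $r>0$, it holds that $\PP_k(|\pp(\eta)|\le r)\lesssim r^2/P(\eta)^2$. Consequently,
\begin{gather}
\E_k\frac1{|\pp(\eta)|}\lesssim\frac1{P(\eta)},\qquad\E_k\frac{\mathbf 1_{\{|\pp(\eta)|\le r\}}}{|\pp(\eta)|}\lesssim\frac r{P(\eta)^2},\label{eq:mom1}\\
\E_k\big[w(\xi_-+\eta)^2+w(\xi_+-\eta)^2\big]\lessapprox\frac{T^4}{(T+P(\eta))^2}.\label{eq:mom2}
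\end{gather}
\end{lemma}

\begin{proof}
Since $|\eta\times(\eta-k)|=|k||\eta^\perp|$, we have $P(\eta)\le|\eta\cdot(\eta-k)|+2T|\eta^\perp|$. Also, $|\pp(\eta)-\eta\cdot(\eta-k)|\le6T|\eta^\perp|$. If $|\eta\cdot(\eta-k)|>12T|\eta^\perp|$, then $|\pp(\eta)|\gtrsim P(\eta)$ for every $\rho$ and the claim is clear.

Otherwise $P(\eta)\le14T|\eta^\perp|$. Let $\tau=|\rho|$ and $\tau'=|\nu|$, and let $\vartheta$ be the angle from $\eta^\perp$ to $\rho$. Then
\[
(\rho\cdot\eta,\nu\cdot\eta)=|\eta^\perp|(\tau\cos\vartheta,-\tau'\sin\vartheta).
\]
The map $(\tau,\vartheta)\mapsto(\tau\cos\vartheta,\tau'\sin\vartheta)$ is injective, and its Jacobian $\tau'\cos^2\vartheta+(\tau^2/\tau')\sin^2\vartheta$ is comparable to $T$. Thus $\pp(\eta)$ has a density on $\mathbb C$ bounded by $C(T|\eta^\perp|)^{-2}$, which proves the claim.

The bounds \eqref{eq:mom1} follow by summing over dyadic values of $|\pp|$. For \eqref{eq:mom2}, use \eqref{eq:p}, \eqref{eq:flip} and
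\begin{equation}\label{eq:wdyadic}
w^2\lesssim\sum_\lambda(T/\lambda)^2\mathbf 1_{\{d_\rho\le\lambda\}},
\end{equation}
where $\lambda$ runs over the powers of two in $[1,2T]$.
\end{proof}

\begin{lemma}\label{lm:HS}
For every $\eta\in\R^3$,
\[
\E\int w(\xi)^2w(\xi+\eta)^2d\xi\lessapprox T^5(1+|\eta|)^{-2}.
\]
\end{lemma}

\begin{proof}
We may assume $|\eta|\lesssim T$. By \eqref{eq:wdyadic} and symmetry, it is enough to show that, for $1\le\lambda\le\lambda'\le2T$, the set
\[
W=\{\xi:\ d_\rho(\xi)\le\lambda,\ d_\rho(\xi+\eta)\le\lambda'\}
\]
satisfies $\E|W|\lessapprox T\lambda^2\lambda'^2(1+|\eta|)^{-2}$.

If $\xi\in W$, the points $\xi_0\in\Sigma_\rho$ with $|\xi_0-\xi|\le2\lambda$ fill an arc of length $\gtrsim\lambda$, and they satisfy $d_\rho(\xi_0+\eta)\le3\lambda'$. By Fubini's theorem,
\[
|W|\lesssim\lambda^2\,{\rm length}\{\xi_0\in\Sigma_\rho:\ d_\rho(\xi_0+\eta)\le3\lambda'\}.
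\]
Choose $k$ uniformly on $\mathbb S^2$ and then $\rho$ according to $\PP_k$. Given $\rho$, the point $\xi_-$ is uniform on $\Sigma_\rho$. By Lemma \ref{lm:prob}, the expected length is at most a constant times
\[
T\int_{\mathbb S^2}\min\big(1,\lambda'^2/|\eta^\perp|^2\big)dk\lessapprox T\lambda'^2(1+|\eta|)^{-2}.\qedhere
\]
\end{proof}

\section{The unique continuation}\label{sec:ucp}

This section only requires $\alpha>1/2$. Let $O=\{r_1<|x-x_0|<r_2\}$ with $r_1>0$, and let $\varphi=\exp(-\lambda_*|x-x_0|^2)$ and $\Delta_\varphi=e^{T\varphi}\Delta e^{-T\varphi}$. We recall the classical Carleman estimate \cite[Chapter VIII]{H63}: if $\lambda_*$ is large enough, then for all large $T$,
\begin{equation}\label{eq:classical}
T^{3/2}\|u\|+T^{1/2}\|\nabla u\|\lesssim\|\Delta_\varphi u\|,\qquad u\in C_0^\infty(O).
\end{equation}

\begin{lemma}\label{lm:carleman}
Let $c\in C^{0,\alpha}$ have compact support, with $\alpha>1/2$. If $E\in L^2(\R^3)^3$ is supported in a fixed compact subset of $O$ and the right-hand side below is finite, then for large $T$,
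\[
T^{1/2}\|e^{T\varphi}E\|\lesssim\|e^{T\varphi}\nabla\times E\|+\|e^{T\varphi}\nabla\cdot(e^{2c}E)\|.
\]
\end{lemma}

\begin{proof}
We first shift \eqref{eq:classical} down by two derivatives. Put $\Lambda=T^2-\Delta$. Expanding $\Delta_\varphi$, we see that \eqref{eq:classical} implies $\|\Lambda u\|\lesssim T^{1/2}\|\Delta_\varphi u\|$ for all $u\in H^2$ with compact support in $O$.

Let $v\in L^2$ be supported in the given compact set, and let $\psi\in C_0^\infty(O)$ equal one on that set. For $u=\psi\Lambda^{-1}v$, we have
\begin{align*}
\Lambda u&=v-[\Delta,\psi]\Lambda^{-1}v,\\
\Delta_\varphi u&=\psi\Lambda^{-1}\Delta_\varphi v+\psi\Lambda^{-1}[\Lambda,\Delta_\varphi]\Lambda^{-1}v+[\Delta_\varphi,\psi]\Lambda^{-1}v.
\end{align*}
Each of the three commutator terms has norm $O(T^{-1})\|v\|$. Therefore
\begin{equation}\label{eq:shift}
\|v\|\lesssim T^{1/2}\|\Lambda^{-1}\Delta_\varphi v\|.
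\end{equation}

By Lemma \ref{lm:identity}, \eqref{eq:Lc} and \eqref{eq:moll}, we have $\Delta(e^{c^\flat}E)=\mathcal D(\partial)F$ with
\[
|F|\lesssim T^{-\alpha}|E|+T^{-1}\big(|\nabla\times E|+|\nabla\cdot(e^{2c}E)|\big).
\]
The operator $\Lambda^{-1}e^{T\varphi}\mathcal D(\partial)e^{-T\varphi}$ is bounded on $L^2$ uniformly in $T$. Applying \eqref{eq:shift} to $v=e^{T\varphi}e^{c^\flat}E$ gives $\|e^{T\varphi}E\|\lesssim T^{1/2}\|e^{T\varphi}F\|$. The term $T^{1/2-\alpha}\|e^{T\varphi}E\|$ on the right is absorbed by the left-hand side.
\end{proof}

\begin{theorem}\label{tm:ucp}
Let Assumption \ref{as} hold with $\alpha>1/2$. If $U\in L^2_{loc}$ solves \eqref{eq:model} in a connected open set and vanishes on a nonempty open subset, then $U\equiv0$.
\end{theorem}

\begin{proof}
It suffices to show that if $U$ is defined near $\{|x-x_0|\le3r\}$ and vanishes for $|x-x_0|<r$, then it vanishes for $|x-x_0|<2r$. Take $O=\{r/2<|x-x_0|<4r\}$, and let $\psi\in C_0^\infty(\{|x-x_0|<3r\})$ equal one for $|x-x_0|\le2r$. Since $\nabla\cdot(\varepsilon E)=\nabla\cdot(\mu H)=0$, Lemma \ref{lm:carleman} applied to $\psi E$ and $\psi H$ yields
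\[
T^{1/2}\|e^{T\varphi}\psi U\|\lesssim\|e^{T\varphi}\psi U\|+\big\|e^{T\varphi}|\nabla\psi|U\big\|.
\]
We absorb the first term on the right and let $T\to\infty$. The conclusion follows because $\varphi$ is strictly decreasing in $|x-x_0|$.
\end{proof}

\section{The Lippmann--Schwinger equation}\label{sec:LS}

\subsection{Well-posedness}

We use Rellich's lemma in the following form \cite[Chapter 6]{CK13}. A radiating solution of the free Maxwell system outside a ball vanishes there if its far-field pattern is zero, or if $\Re\int n\cdot(E\times\overline H)\,ds\le0$ over a surrounding sphere. In particular, an entire radiating solution is zero. By \eqref{eq:source}, the scattering problem is then equivalent to
\begin{equation}\label{eq:LS}
U=U^i+\mathcal K_{\Phi_0}U.
\end{equation}

\begin{theorem}\label{tm:direct}
Let Assumption \ref{as} hold with $\alpha>1/2$. Then $I-\mathcal K_{\Phi_0}$ is invertible on $L^2(B)^6$. Hence the problem \eqref{eq:model}--\eqref{eq:radiation} has a unique solution, which depends continuously on $U^i|_B\in L^2(B)^6$.
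\end{theorem}

\begin{proof}
By Lemma \ref{lm:fred}, we only need to consider $U^i=0$. In that case $U$ is radiating, and
\[
\Re\int_{\partial B}n\cdot(E\times\overline H)\,ds=-\omega\int_B\big(\Im\varepsilon\,|E|^2+\Im\mu\,|H|^2\big)dx\le0.
\]
Thus $U=0$ outside $B$, and $U\equiv0$ by Theorem \ref{tm:ucp}.
\end{proof}

The data enter the proof of Theorem \ref{tm:main} only through the next lemma, whose conclusion is invariant under \eqref{eq:sym}.

\begin{lemma}\label{lm:data}
Under either hypothesis of Theorem \ref{tm:main}, for each solution $U_1$ of \eqref{eq:model} in $\R^3$ with the first medium there is a solution $U_2$ with the second medium such that $U_2=U_1$ outside $B$.
\end{lemma}

\begin{proof}
In case (ii), replace $U_1$ in $\Omega$ by a solution for the second medium with the same Cauchy data.

In case (i), we first check that every entire solution lies in the closed span of the plane waves in $L^2(B)^6$. Suppose that $J\in L^2(B)^6$ satisfies
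\[
\int(E^i\cdot J_1-H^i\cdot J_2)\,dx=0
\]
for all plane waves. Up to the factor $\omega^2/4\pi$, these integrals are the components of the far-field pattern of $\Phi_0*\mathcal MJ$. This field therefore has compact support. Using \eqref{eq:source} and integrating by parts, we find that the same integral vanishes for every entire solution. The Hahn--Banach theorem gives the assertion.

By Rellich's lemma, the two scattered fields agree outside $B$ for each incident plane wave. By Theorem \ref{tm:direct}, they agree there for every entire incident field. Now $U_1$ is the total field of the first medium for the entire field $U^i=U_1-\mathcal K_{\Phi_0}U_1$. We take for $U_2$ the total field of the second medium for the same $U^i$.
\end{proof}

\subsection{Born series}

From now on, $\alpha>5/6$ and two media are fixed. We drop the index $j$ in statements that apply to both, and we write $X=(a_1,b_1,a_2,b_2)$. For $F\in L^2(B)$, extended by zero, define
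\[
\G F=\big(e^{-\rho\cdot x}\,\Phi_\rho*\mathcal D(\partial)(e^{\rho\cdot x}F)\big)\big|_B.
\]
This is the compression to $B$ of the Fourier multiplier $\mathcal D(\rho+\ii\xi)/p_\rho(\xi)$, which is $O(1+T/d_\rho)$ by \eqref{eq:p}.

The compression is unchanged if we multiply the convolution kernel by a fixed function in $C_0^\infty$ equal to one near $\overline B-\overline B$. This convolves the symbol with a Schwartz function. Since $d_\rho$ is $1$-Lipschitz and $1/d_\rho$ is uniformly integrable over unit balls, the new symbol is $O(1+T/(1+d_\rho))$. Thus $\G$ is the compression of a multiplier $m_\rho$ with
\begin{equation}\label{eq:G}
|m_\rho|\lesssim1+w,\qquad\text{and in particular}\qquad\|\G\|\lesssim T.
\end{equation}

This only gives $\|\G A\|\lesssim T^\theta$. To do better, put
\[
\mathfrak h(\rho)^2=\iint w(\xi)^2w(\xi+\eta)^2\min(1,|\eta|/T)^4|\hat X(\eta)|^2d\xi d\eta,
\]
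and call $\rho$ \emph{admissible} if $\mathfrak h(\rho)\le T^\alpha/\log T$.

\begin{lemma}\label{lm:Born}
We have $\PP(\rho\text{ is not admissible})\lessapprox T^{4\theta-1}$. For admissible $\rho$, it holds that $\|(\G A)^2\|\le1/2$, so the Born series $\sum_{l\ge0}(-\G A)^l$ converges to $(I+\G A)^{-1}$. The operator $\mathcal R=(I+\G A)^{-1}\G$ satisfies $\|\mathcal R\|\lesssim T$ and
\begin{equation}\label{eq:res}
\mathcal R=\G-\G A\mathcal R=\G-\mathcal RA\G.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lm:HS} and \eqref{eq:dyadic}, $\E\,\mathfrak h^2\lessapprox T^{3-2\alpha}$. Chebyshev's inequality gives the first claim, since $3-4\alpha=4\theta-1$.

Split $m_\rho$ into its part on $\{d_\rho\le T\}$, which is $O(w)$, and its remaining part, which is $O(1)$. By \eqref{eq:A}, the operator $w(D)A'w(D)$ has Hilbert--Schmidt norm $O(\mathfrak h(\rho))$. Therefore
\[
\|\G A\G\|\lesssim\mathfrak h(\rho)+T\|A'\|_\infty+T^2\|A''\|_\infty\lesssim T^\alpha/\log T+T^{2\theta}.
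\]
Since $2\theta<\alpha$ and $\|A\|_\infty\lesssim T^{-\alpha}$, we obtain $\|(\G A)^2\|\le1/2$ for large $T$. The bound on $\mathcal R$ follows from
\[
\mathcal R=\big(I-(\G A)^2\big)^{-1}(\G-\G A\G),
\]
and \eqref{eq:res} follows from the definition of $\mathcal R$.
\end{proof}

Let $0<|k|\le2T^{1/2}$ and $\rho\perp k$. We set
\begin{gather*}
\zeta=\rho+\ii\xi_-,\qquad\zeta'=-\rho-\ii\xi_+,\qquad y=\rho/|\rho|^2,\\
\mathbf e=\zeta+\omega^2y,\qquad\mathbf h=-\ii\omega\,\zeta\times y.
\end{gather*}
Then $|\mathbf e|\lesssim T$, $|\mathbf h|\lesssim1$ and $|y|\le1/T$. Moreover,
\begin{equation}\label{eq:algebra}
\begin{gathered}
\zeta\cdot\zeta=\zeta'\cdot\zeta'=-\omega^2,\qquad\zeta+\zeta'=-\ii k,\qquad\zeta\cdot\mathbf e=y\cdot k=0,\\
y\cdot\zeta'=-1,\qquad\zeta'\cdot\mathbf e=-|k|^2/2,\qquad y\cdot\mathbf e=1+O(T^{-2}).
\end{gathered}
\end{equation}
In particular, $U_0=(\mathbf e,\mathbf h)e^{\zeta\cdot x}$ is an entire solution. On $B$, define
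\[
v_0=(\mathbf e,\mathbf h)e^{\ii\xi_-\cdot x},\qquad v_0'=\mathcal D(-\zeta')^\top(y,0)\,e^{-\ii\xi_+\cdot x}.
\]
Both functions are $O(T)$. For admissible $\rho$, the scattering transform of the medium is
\[
t(k,\rho)=\int_Bv_0'\cdot A(I+\G A)^{-1}v_0\,dx.
\]

\begin{lemma}\label{lm:t}
Under the hypotheses of Theorem \ref{tm:main}, $t_1(k,\rho)=t_2(k,\rho)$ for every admissible $\rho\perp k$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the space of distributions $\Phi_\rho*F$ with $F$ compactly supported. It contains every compactly supported distribution $u$, because $u=\Phi_\rho*Lu$.

Suppose that $U$ solves \eqref{eq:model} and $U-U_0\in\mathcal S$. Since $Y-U$ has compact support, $Y-U_0=\Phi_\rho*F$ for some compactly supported $F$. Applying $L$ and using \eqref{eq:system}, we find $F=-\mathcal D(\partial)(AY)$. Hence $v=e^{-\rho\cdot x}Y|_B$ solves $(I+\G A)v=v_0$, and
\begin{equation}\label{eq:tpair}
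t(k,\rho)=\big\langle\mathcal D(\partial)(AY),(y,0)e^{\zeta'\cdot x}\big\rangle.
\end{equation}

The same argument with $U_0$ replaced by zero shows that $I-\mathcal K_{\Phi_\rho}$ is injective on $L^2(B)^6$. By Lemma \ref{lm:fred}, it is invertible. So the first medium has a solution $U_1$ with $U_1-U_0\in\mathcal S$. Let $U_2$ be given by Lemma \ref{lm:data}. Then $U_2-U_0\in\mathcal S$, and $Y_1-Y_2$ has compact support. By \eqref{eq:system} and \eqref{eq:tpair},
\[
t_1-t_2=-\big\langle L(Y_1-Y_2),(y,0)e^{\zeta'\cdot x}\big\rangle=0,
\]
since $Le^{\zeta'\cdot x}=0$.
\end{proof}

\section{The inverse scattering problem}\label{sec:inv}

Since $(I+\G A)^{-1}=I-\mathcal RA$, we may write
\begin{equation}\label{eq:split}
t=t^{(1)}-t^{(2)}+\mathfrak r,\qquad t^{(1)}=\int_Bv_0'\cdot Av_0\,dx,\qquad t^{(2)}=\int_Bv_0'\cdot A'\G A'v_0\,dx.
\end{equation}
The first two terms are defined for all $\rho\perp k$, and the residual $\mathfrak r$ for admissible $\rho$. We examine the three terms in turn. We use the notation
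\[
f=a_1-a_2,\qquad g=b_1-b_2,\qquad S=a_1+a_2,\qquad V=\omega^2(\varepsilon_1\mu_1-\varepsilon_2\mu_2),
\]
and $\mathcal A_N=\{k:N\le|k|\le2N\}$. When $f\in H^s$ is assumed, constants may depend on $\|f\|_{H^s}$.

If $f\in H^s$ with $s>1+\theta$, then $S\in H^{2-s}$ because $2-s<\alpha$. The product $\nabla f\cdot\nabla S$ is then defined by the duality between $H^{s-1}$ and $H^{1-s}$, and for each $k$,
\begin{equation}\label{eq:dominant}
\int|\eta||k-\eta|\,|\hat f(\eta)||\hat X(k-\eta)|\,d\eta<\infty.
\end{equation}

\subsection{The analysis of $t^{(1)}$}

Define the bilinear expression
\[
\mathcal N(u,v)=\mathcal F\Big[\nabla u^\flat\cdot\nabla v^\flat-2u^\sharp\big(\mathbf e\cdot\nabla v^\flat+y\cdot(\nabla^2v^\flat)\mathbf e\big)\Big](k),
\]
and put $\mathcal N_*=\mathcal N(f,a_1)+\mathcal N(a_2,f)$.

\begin{lemma}\label{lm:t1}
Uniformly in $k$ and $\rho$,
\begin{equation}\label{eq:t1}
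t_1^{(1)}-t_2^{(1)}=-|k|^2\hat f(k)-\hat V(k)+\mathcal N_*+O(T^{3\theta-1}).
\end{equation}
If $f\in H^{1+\theta-\sigma}$ with $0\le\sigma\le1/3$, then
\[
\big\|\sup_\rho|\mathcal N_*|\big\|_{L^2(|k|\le2T^{1/2})}\lesssim T^\sigma+T^\theta.
\]
If $f\in H^s$ with $s>1+\theta$, then for each fixed $k\ne0$, $\mathcal N_*$ tends to $\mathcal F[\nabla f\cdot\nabla S](k)$ as $T\to\infty$, uniformly in $\rho$.
\end{lemma}

\begin{proof}
The number $t^{(1)}$ is obtained by inserting $(\mathcal E,\mathcal H)=U_0$ into the terms of \eqref{eq:E} other than $L\mathcal E$, and pairing with $ye^{\zeta'\cdot x}$. We use \eqref{eq:moll}, \eqref{eq:Lc}, \eqref{eq:algebra} and $|k|^2\le4T$. The contributions are as follows.
\begin{itemize}
\item The term $\Delta a^\flat-2\nabla^2a^\flat$ gives $-|k|^2\widehat{a^\flat}(k)+O(T^{-1})$, since $y\cdot k=0$.
\item The term $-\nabla\nabla\cdot(\beta_a\mathcal E)$ gives $-\frac12|k|^2\widehat{\beta_a}(k)=-|k|^2\widehat{a^\sharp}(k)+O(T^{2\theta-1})$.
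\item The terms $(\nabla a^\flat\cdot\nabla a^\flat)\mathcal E$, $-\nabla(\beta_a\nabla a^\flat\cdot\mathcal E)$ and $-\beta_a(\nabla^2a^\flat)\mathcal E$ together give $\mathcal N(a,a)+O(T^{3\theta-1})$.
\item The term $\sum_j\partial_j(\beta_a\mathcal E_j\nabla a^\flat)$ gives $\frac12|k|^2y\cdot\mathcal F[\beta_a\nabla a^\flat](k)=O(T^{2\theta-1})$, and the last term of \eqref{eq:Lc} gives $O(T^{3\theta-1})$.
\item The term $\omega^2-\kappa^2(1+\beta_a)$ gives $\omega^2\mathcal F[1-\varepsilon\mu](k)+O(T^{-\alpha})$, and the two terms containing $\mathcal H$ give $O(T^{-\alpha})$.
\end{itemize}
Subtracting the results for the two media proves \eqref{eq:t1}.

If $f\in H^{1+\theta-\sigma}$, then
\[
T\|f^\sharp\|+\|\nabla f^\flat\|+T^{-1}\|\nabla^2f^\flat\|\lesssim1+T^{\sigma-\theta}.
\]
The second assertion follows from this, \eqref{eq:moll}, the bounds on $\mathbf e$ and $y$, and Plancherel's theorem.

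Finally, $\mathcal N(u,v)=(2\pi)^{-3}\int m(\eta)\hat u(k-\eta)\hat v(\eta)d\eta$ for a symbol $m$. By \eqref{eq:dyadic}, we have $|m|\lesssim|\eta||k-\eta|$, and $m\to-(k-\eta)\cdot\eta$ for each $\eta$, uniformly in $\rho$. The last assertion follows from \eqref{eq:dominant} and dominated convergence.
\end{proof}

\subsection{The analysis of $t^{(2)}$}

The matrix $A'$ does not couple $\mathcal E$ and $\mathcal H$. Taking Fourier transforms, we get
\[
t^{(2)}=(2\pi)^{-3}\int\frac{y\cdot\ell(k-\eta,\zeta')\,\ell(\eta,\zeta+\ii\eta)\,\mathbf e}{\pp(\eta)}\,\hat a(k-\eta)\hat a(\eta)\,d\eta,
\]
where
\[
\ell(\eta,z)=(2\eta\eta^\top-|\eta|^2I)\hat\phi(\eta/T)-2zz^\top\big(1-\hat\phi(\eta/T)\big).
\]
By \eqref{eq:flip}, the difference $t_1^{(2)}-t_2^{(2)}$ is a sum of two terms $\mathcal B(k,\rho)$ and $\mathcal B(k,-\rho)$, each of the form
\begin{equation}\label{eq:B}
\mathcal B=\int\frac{q(\eta)}{\pp(\eta)}\,\hat u(k-\eta)\hat f(\eta)\,d\eta,\qquad u\in\{a_1,a_2\}.
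\end{equation}
The symbols $q$ depend on $k$ and $\rho$. By \eqref{eq:dyadic} and $|y||\mathbf e|\lesssim1$, they satisfy
\begin{equation}\label{eq:q}
|q(\eta)|\lesssim|\eta|^2|k-\eta|^2,\qquad|\partial_\eta^\gamma q(\eta)|\lesssim M^{2-|\gamma|}\min(M,T)^2,
\end{equation}
where the second bound holds whenever $|\eta|$ and $|k-\eta|$ lie in $[M/4,4M]$.

The next lemma lets us apply Parseval's identity in $k$, although the multiplier itself depends on $k$.

\begin{lemma}\label{lm:parseval}
Let $J$ run over a grid of cubes of side $\lambda$, and let $J^*$ be the concentric cube of side $3\lambda$. Suppose that $m=m_{k,\rho}(\eta)$ satisfies $|\partial_\eta^\gamma m|\le\mathfrak m_J(k,\rho)\lambda^{-|\gamma|}$ on $J^*$ for $|\gamma|\le4$. Then, for $u\in L^2\cap L^\infty$ and $v\in L^2$,
\[
\Big\|\E_k\Big|\int m\,\hat u(k-\eta)\hat v(\eta)d\eta\Big|\Big\|_{L^2(\mathcal A_N)}\lesssim\sup_{k\in\mathcal A_N}\Big(\sum_J(\E_k\mathfrak m_J)^2\Big)^{1/2}\|u\|_\infty\|v\|.
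\]
\end{lemma}

\begin{proof}
Multiply $m$ by a cutoff which equals one on $J$ and is supported in $J^*$, and expand in a Fourier series on $J^*$. On $J$, this gives
\[
m=\sum_{l\in\mathbb Z^3}c_{J,l}(k,\rho)e^{2\pi\ii l\cdot\eta/(3\lambda)},\qquad|c_{J,l}|\lesssim\mathfrak m_J(1+|l|)^{-4}.
\]
The integral therefore equals $(2\pi)^3\sum_{J,l}c_{J,l}\,\widehat{uv_{J,l}}(k)$, where $v_{J,l}$ is a translate of $\mathbf 1_J(D)v$ and does not depend on $k$ or $\rho$. Take $\E_k$ of the absolute value and apply the Cauchy--Schwarz inequality in $J$. The result follows from
\[
\sum_J\|uv_{J,l}\|^2\le\|u\|_\infty^2\|v\|^2
\]
and summation in $l$.
\end{proof}

\begin{theorem}\label{tm:t2}
\begin{itemize}
\item[(i)] Let $f\in H^{1+\theta-\sigma}$ with $0\le\sigma\le1/3$, and let $1\le N^2\le Q\le T$. If $K\subset\mathcal A_N$ is measurable with $|K|\lessapprox N^3(Q/T)^2$, then
\[
\big\|\E_k|t_1^{(2)}-t_2^{(2)}|\big\|_{L^2(K)}\lessapprox N^{1/2}Q^\sigma+T^\sigma+N^{1/2+\theta}.
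\]
\item[(ii)] If $f\in H^s$ with $s>1+\theta$, then $\E_k|t_1^{(2)}-t_2^{(2)}|\to0$ as $T\to\infty$ for each fixed $k\ne0$.
\end{itemize}
\end{theorem}

\begin{proof}
It suffices to treat \eqref{eq:B}. By \eqref{eq:mom1} and \eqref{eq:q},
\begin{equation}\label{eq:qp}
\E_k\Big|\frac{q(\eta)}{\pp(\eta)}\Big|\lesssim|\eta||k-\eta|\min\Big(1,\frac{|\eta||k-\eta|}{T|\eta^\perp|}\Big).
\end{equation}
Thus (ii) follows from \eqref{eq:dominant} and dominated convergence.

To prove (i), let $\psi_0$ be a smooth radial function equal to one on the unit ball and supported in the ball of radius two, and let $\psi=\psi_0-\psi_0(2\cdot)$. We use the same letters for the analogous functions on $\mathbb C$. Write $\mathcal B=\mathcal B_0+\sum_M\mathcal B_M$ according to
\[
1=\psi_0(\eta/(16N))+\sum_M\psi(\eta/M),\qquad M=32N,\ 64N,\dots.
\]

\emph{The term $\mathcal B_0$.} Here $|\eta|,|k-\eta|\lesssim N$. By \eqref{eq:qp}, \eqref{eq:dyadic} and the Cauchy--Schwarz inequality,
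\[
(\E_k|\mathcal B_0|)^2\lesssim N^{2\theta}\int_{|\eta|\le32N}|\eta|^2|\hat f(\eta)|^2\min\Big(1,\frac{N|\eta|}{T|\eta^\perp|}\Big)^2d\eta.
\]
The integral of the last factor over $k\in\mathcal A_N$ is $\lessapprox N^3(N/T)^2\le N$. Hence
\[
\|\E_k|\mathcal B_0|\|_{L^2(K)}\lessapprox N^{1/2}(N^\theta+N^\sigma).
\]

In $\mathcal B_M$, both $|\eta|$ and $|k-\eta|$ lie in $[M/4,4M]$. We may therefore replace $u$ and $f$ by smooth Littlewood--Paley pieces $u_M$ and $f_M$, which satisfy
\begin{equation}\label{eq:pieces}
(\|u_M\|_\infty+\|u_M\|)\,\|f_M\|\lesssim M^{-\alpha}M^{-1-\theta+\sigma}=M^{\sigma-2}.
\end{equation}

\emph{The terms with $M\ge20T$.} Here $|\pp|\gtrsim M^2$. Lemma \ref{lm:parseval} applies with $\lambda=M$, a bounded number of cubes, and $\mathfrak m_J\lesssim T^2$. These terms contribute at most $C\sum_{M\ge20T}T^2M^{\sigma-2}\lesssim T^\sigma$.

\emph{The terms with $M<20T$.} For $|\eta|\lesssim M$, we have $|\pp|\lesssim TM$, $|\nabla\pp|\lesssim T$ and $|\nabla^2\pp|\lesssim1$. On the support of $\psi(\eta/M)$, we also have $P(\eta)\gtrsim M^2+T|\eta^\perp|$. For a number $\lambda_0\in(0,M]$ to be chosen below, we insert
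\[
1=\psi_0\big(\pp/(T\lambda_0)\big)+\sum_\lambda\psi\big(\pp/(T\lambda)\big),\qquad\lambda=2\lambda_0,\ 4\lambda_0,\dots.
\]
Only the values $\lambda\lesssim M$ occur.

The multiplier $m=\psi(\eta/M)\psi(\pp/(T\lambda))q/\pp$ satisfies
\[
|\partial^\gamma m|\lesssim M^4(T\lambda)^{-1}\lambda^{-|\gamma|}.
\]
For each cube $J$ of side $\lambda$ such that $J^*$ meets $\{M/2\le|\eta|\le2M\}$, fix a point $\eta_J$ in the intersection. Then $m$ vanishes on $J^*$ unless $|\pp(\eta_J)|\lesssim T\lambda$. By Lemma \ref{lm:prob}, we may take $\mathfrak m_J$ with
\[
\E_k\mathfrak m_J\lesssim\frac{M^4}{T\lambda}\,\frac{\lambda^2}{(\lambda+M^2/T+|\eta_J^\perp|)^2}.
\]
Comparing the sum with an integral over a ball of radius $CM$, we obtain
\[
\sum_J(\E_k\mathfrak m_J)^2\lesssim\frac{M^8\lambda^2}{T^2}\,\frac M{\lambda^3}\int_{\R^2}\frac{dz}{(M^2/T+|z|)^4}\lesssim\frac{M^5}\lambda.
\]
By Lemma \ref{lm:parseval} and \eqref{eq:pieces}, the pieces with $\lambda>\lambda_0$ contribute in total at most
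\begin{equation}\label{eq:far}
CM^\sigma(M/\lambda_0)^{1/2}.
\end{equation}

For the remaining piece we use absolute values. By \eqref{eq:mom1}, its $\E_k$-average is at most
\[
CT\lambda_0\int_{M/2\le|\eta|\le2M}|\hat u_M(k-\eta)||\hat f_M(\eta)|\big(1+T|\eta^\perp|/M^2\big)^{-2}d\eta.
\]
For each such $\eta$,
\[
\int_K\big(1+T|\eta^\perp|/M^2\big)^{-4}dk\lesssim\min\big(|K|,N^3(M/T)^2\big)\lessapprox N^3\min(Q,M)^2/T^2.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:pieces}, the $L^2(K)$ norm of this piece is
\begin{equation}\label{eq:near}
\lessapprox M^\sigma(\lambda_0/M)\Theta,\qquad\Theta=N^{3/2}\min(1,Q/M).
\end{equation}

Choose $\lambda_0=M(1+\Theta)^{-2/3}$. Since $0\le\sigma\le1/3$, the bounds \eqref{eq:far} and \eqref{eq:near} give
\[
\|\E_k|\mathcal B_M|\|_{L^2(K)}\lessapprox M^\sigma(1+\Theta)^{1/3}\lesssim T^\sigma+N^{1/2}Q^\sigma.
\]
There are $O(\log T)$ such values of $M$, and the proof is complete.
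\end{proof}

\subsection{The analysis of the residual}

Define a function of $\hat k\in\mathbb S^2$ by
\[
\Gamma_T(\hat k)=T^{2\theta}+\int\frac{|\eta|^2|\hat X(\eta)|^2}{(|\eta|/T+|\eta^\perp|/|\eta|)^2}\,d\eta.
\]

\begin{lemma}\label{lm:r}
It holds that $\E_k\big[|\mathfrak r|\,\mathbf 1_{\{\rho\ {\rm admissible}\}}\big]\lessapprox T^{2\theta-1}\Gamma_T(\hat k)$.
\end{lemma}

\begin{proof}
Let
\[
\Psi=\|\G A'v_0\|+\|\G^\top(A')^\top v_0'\|,
\]
where $\top$ denotes the transpose with respect to the bilinear pairing. By \eqref{eq:split},
\[
-\mathfrak r=\int_Bv_0'\cdot\big(A'(\mathcal R-\G)A'+A'\mathcal RA''+A''\mathcal RA'+A''\mathcal RA''\big)v_0\,dx.
\]
By \eqref{eq:res}, we have
\[
\mathcal R-\G=-\G(A-A\mathcal RA)\G,\qquad\mathcal R=\G(I-A\mathcal R)=(I-\mathcal RA)\G.
\]
Moreover, $\|A-A\mathcal RA\|\lesssim T^{2\theta-1}$, $\|A\mathcal R\|+\|\mathcal RA\|\lesssim T^\theta$ and $\|A''v_0\|+\|(A'')^\top v_0'\|\lesssim T^{2\theta-1}$. Hence
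\[
|\mathfrak r|\lesssim T^{2\theta-1}\Psi^2+T^{3\theta-1}\Psi+T^{4\theta-1}\lesssim T^{2\theta-1}(\Psi^2+T^{2\theta}).
\]
By \eqref{eq:G},
\[
\Psi^2\lesssim T^2\int|\widehat{A'}(\eta)|^2\big(1+w(\xi_-+\eta)^2+w(\xi_+-\eta)^2\big)d\eta.
\]
Since $|k|^2\le4T$, we have $T+P(\eta)\gtrsim|\eta|^2+T|\eta^\perp|$. Now \eqref{eq:A} and \eqref{eq:mom2} give $\E_k\Psi^2\lessapprox\Gamma_T(\hat k)$.
\end{proof}

For some directions $\hat k$, most of the $\rho\perp k$ may be inadmissible, or $\Gamma_T$ may be large. Such directions are rare.

\begin{lemma}\label{lm:directions}
Let $T^{4\theta}\lesssim Q\le T$. There is a set $\mathcal X_T\subset\mathbb S^2$ with $|\mathcal X_T|\lessapprox(Q/T)^2$ such that $\PP_k(\rho\text{ is admissible})\ge1/2$ for $\hat k\notin\mathcal X_T$, and
\[
\|\Gamma_T\|_{L^2(\mathbb S^2\setminus\mathcal X_T)}\lessapprox TQ^{2\theta-1}.
\]
Moreover, $\|\Gamma_T\|_{L^1(\mathbb S^2)}\lessapprox T^{2\theta}$.
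\end{lemma}

\begin{proof}
Let $h(\hat\rho)\in[0,1]$ be the proportion of those $\tau\in[T,2T]$ for which $\tau\hat\rho$ is not admissible. By Lemma \ref{lm:Born},
\[
\|h\|_{L^2}^2\le\|h\|_{L^1}\lessapprox T^{4\theta-1}\lesssim Q/T.
\]
The probability $\PP_k(\rho\text{ is not admissible})$ is the mean $\mathsf Fh(\hat k)$ of $h$ over the great circle orthogonal to $\hat k$. On spherical harmonics of degree $l$, the Funk transform $\mathsf F$ is multiplication by the value at zero of the $l$-th Legendre polynomial, which is $O((1+l)^{-1/2})$. Thus $\mathsf F$ maps $L^2(\mathbb S^2)$ into $H^{1/2}(\mathbb S^2)\subset L^4(\mathbb S^2)$, and
\[
|\{\mathsf Fh>1/2\}|\lesssim\|h\|_{L^2}^4\lessapprox(Q/T)^2.
\]

Write $\Gamma_T=T^{2\theta}+\Gamma'+\Gamma''$, where $\Gamma'$ is the integral over $|\eta|\le Q$ and $\Gamma''$ is the integral over $|\eta|>Q$. As a function of $\hat k$, the kernel $(r+|\eta^\perp|/|\eta|)^{-2}$ has $L^1$ norm $O(\log(2+1/r))$ and $L^2$ norm $O(1/r)$. By \eqref{eq:dyadic},
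\[
\|\Gamma'\|_{L^1}\lessapprox Q^{2\theta},\qquad\|\Gamma''\|_{L^2}\lesssim TQ^{2\theta-1}.
\]
The choice $Q=T$ gives the last assertion.

Finally, let
\[
\mathcal X_T=\{\mathsf Fh>1/2\}\cup\{\Gamma'>Q^{2\theta}(T/Q)^2\}.
\]
By Chebyshev's inequality, $|\mathcal X_T|\lessapprox(Q/T)^2$. Off $\mathcal X_T$, we have $\|\Gamma'\|_{L^2}^2\le\|\Gamma'\|_{L^\infty}\|\Gamma'\|_{L^1}\lessapprox(TQ^{2\theta-1})^2$. Since also $T^{2\theta}\le TQ^{2\theta-1}$, the lemma follows.
\end{proof}

\subsection{The proof of Theorem \ref{tm:main}}

We combine Lemma \ref{lm:t} with \eqref{eq:split} and \eqref{eq:t1}, and average over the admissible $\rho\perp k$. By Lemma \ref{lm:r}, whenever $\PP_k(\rho\text{ is admissible})\ge1/2$, we obtain for any number $z$
\begin{equation}\label{eq:key}
\big||k|^2\hat f(k)+\hat V(k)-z\big|\le\sup_\rho|\mathcal N_*-z|+2\E_k|t_1^{(2)}-t_2^{(2)}|+\mathfrak e_T(\hat k),
\end{equation}
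where $0\le\mathfrak e_T\lessapprox T^{2\theta-1}\Gamma_T$. The rest of the proof has three steps.

\medskip
\noindent\emph{Step 1: $f\in H^s$ for some $s>1+\theta$.} Let $\delta=1/6-\theta>0$. We claim that, for $0\le\sigma\le1/3$,
\begin{equation}\label{eq:boot}
f\in H^{1+\theta-\sigma}\quad\Longrightarrow\quad f\in H^{1+\theta-\sigma+\delta/2}.
\end{equation}
The hypothesis holds for $\sigma=1/3$, because $2/3+\theta<\alpha$. Finitely many applications of \eqref{eq:boot} then lead to $\sigma=0$, and one more completes the step.

To prove \eqref{eq:boot}, let $N$ be large and set
\[
Q=N^{3(1-\sigma)}\in[N^2,N^3],\qquad T_j=2^jQ\quad(0\le j\le j_*),
\]
where $N^{1+\delta}\le2^{j_*}<2N^{1+\delta}$. Each $T=T_j$ satisfies $\log T\asymp\log N$. Since $4\theta(3+\delta)\le2$, it also satisfies
\[
T^{4\theta}\lesssim Q^{2\theta(3+\delta)}\le Q.
\]
So Lemma \ref{lm:directions} provides sets $\mathcal X_{T_j}$. Let $K_j$ be the set of those $k\in\mathcal A_N$ for which $j$ is the first index with $\hat k\notin\mathcal X_{T_j}$, and let $K_*$ be the set of those for which there is no such index. Then $|K_j|\lessapprox N^3(Q/T_j)^2$ for all $j$.

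On $K_j$, we use \eqref{eq:key} with $T=T_j$ and $z=0$. Lemma \ref{lm:t1}, Theorem \ref{tm:t2}(i) and Lemma \ref{lm:directions} yield
\[
N^2\|\hat f\|_{L^2(K_j)}\lessapprox1+T^\theta+N^{1/2+\theta}+T^\sigma+N^{1/2}Q^\sigma+N^{3/2}T^{2\theta}Q^{2\theta-1}.
\]
Every term on the right is $O(N^{5/6+\sigma})$, as we now check.
\begin{itemize}
\item We have $T^\theta\lesssim N^{(4+\delta)\theta}\le N^{25/36}$ and $N^{1/2+\theta}\le N^{2/3}$.
\item We have $T^\sigma\lesssim N^{(1+\delta)\sigma}Q^\sigma\le N^{1/2}Q^\sigma$.
\item The exponent of $N$ in $N^{1/2}Q^\sigma$ is $\frac12+\sigma+\sigma(2-3\sigma)\le\frac56+\sigma$.
\item The last term is $O(N^{3/2+2\theta(1+\delta)}Q^{4\theta-1})$, where $2\theta(1+\delta)\le1/3$ and $Q^{4\theta-1}\le Q^{-1/3}=N^{\sigma-1}$.
\end{itemize}
There are $O(\log N)$ indices $j$, so
\begin{equation}\label{eq:good}
\|\hat f\|_{L^2(\mathcal A_N\setminus K_*)}\lessapprox N^{-7/6+\sigma}.
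\end{equation}

The directions in $K_*$ belong to $\mathcal X_{T_{j_*}}$, which has measure $\lessapprox N^{-2-2\delta}$. Hence $K_*$ meets each cube $I$ of the unit grid in a set of measure $\lessapprox N^{-2\delta}$. By the Sobolev embedding theorem,
\[
\sup_I|\hat f|^2\lesssim\sum_{|\gamma|\le2}\int_I|\widehat{x^\gamma f}|^2dk.
\]
As $f$ has compact support, $x^\gamma f\in H^{1+\theta-\sigma}$. Summing over the cubes that meet $\mathcal A_N$, we obtain
\begin{equation}\label{eq:bad}
\|\hat f\|_{L^2(K_*)}\lessapprox N^{-\delta}N^{-1-\theta+\sigma}=N^{-7/6+\sigma}.
\end{equation}
Since $7/6=1+\theta+\delta$, summation of \eqref{eq:good} and \eqref{eq:bad} over dyadic $N$ proves \eqref{eq:boot}.

\medskip
\noindent\emph{Step 2: the high frequency limit.} Let $T\to\infty$ through the powers of two. By Lemmas \ref{lm:Born} and \ref{lm:directions}, the function
\[
\hat k\mapsto\PP_k(\rho\text{ is not admissible})+(\log T)^C\,T^{2\theta-1}\Gamma_T(\hat k)
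\]
has $L^1(\mathbb S^2)$ norm $\lessapprox T^{4\theta-1}$ for any fixed $C$. These norms are summable, so the function tends to zero for almost every $\hat k$.

For $k$ in such a direction, apply \eqref{eq:key} with $z=\mathcal F[\nabla f\cdot\nabla S](k)$. By Step 1, Lemma \ref{lm:t1} and Theorem \ref{tm:t2}(ii), the right-hand side tends to zero. We conclude that
\begin{equation}\label{eq:limit}
\Delta f+\nabla f\cdot\nabla S=V\quad\text{in the distribution sense.}
\end{equation}

To put \eqref{eq:limit} into divergence form, take $r\in(\theta,1/2)$ such that $\nabla f\in H^r$. Let $S_l$ be mollifications of $S$, and test \eqref{eq:limit} with $e^{S_l}\psi$, where $\psi\in C_0^\infty$. This gives
\[
-\int e^{S_l}\nabla f\cdot\nabla\psi\,dx+\big\langle\nabla(S-S_l),e^{S_l}\psi\nabla f\big\rangle=\int Ve^{S_l}\psi\,dx.
\]
The functions $e^{S_l}\psi$ are bounded in $C^{0,\alpha}$ and $r<\alpha$, so $e^{S_l}\psi\nabla f$ is bounded in $H^r$. Also, $\nabla(S-S_l)\to0$ in $H^{-r}$, because $1-r<\alpha$. Letting $l\to\infty$, we obtain the first of the equations
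\begin{equation}\label{eq:final}
\nabla\cdot(e^{a_1+a_2}\nabla f)=e^{a_1+a_2}V,\qquad\nabla\cdot(e^{b_1+b_2}\nabla g)=e^{b_1+b_2}V.
\end{equation}
The second one, together with $g\in H^1$, follows by repeating Steps 1 and 2 after the substitution \eqref{eq:sym}.

\medskip
\noindent\emph{Step 3: unique continuation.} Choose an annulus $O\supset\overline B$ and a weight $\varphi$ as in Section \ref{sec:ucp}. Since $|V|\lesssim|f|+|g|$, Lemma \ref{lm:carleman} applied to $\nabla f$ and $\nabla g$ and the equations \eqref{eq:final} give
\[
T^{1/2}\big(\|e^{T\varphi}\nabla f\|+\|e^{T\varphi}\nabla g\|\big)\lesssim\|e^{T\varphi}f\|+\|e^{T\varphi}g\|.
\]
On the other hand, $\nabla\varphi\ne0$ on $\overline O$ and
\[
\int e^{2T\varphi}\big(2T|\nabla\varphi|^2+\Delta\varphi\big)|f|^2dx=-\int e^{2T\varphi}\nabla\varphi\cdot\nabla|f|^2dx.
\]
Hence $T\|e^{T\varphi}f\|\lesssim\|e^{T\varphi}\nabla f\|$, and likewise for $g$. For large $T$, these inequalities force $f=g=0$. Thus $\varepsilon_1=\varepsilon_2$ and $\mu_1=\mu_2$. \qed

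\begin{remark}
Suppose that $a$ and $b$ are real microlocally isotropic Gaussian fields of order $m\in(3,5)$, in the sense of \cite{LPS08,LW22}. Their realizations lie almost surely in $C^{0,\alpha}$ for every $\alpha<(m-3)/2$; see \cite[Section 1]{LW22}. The direct problem is therefore almost surely well-posed if $m>4$. If $m>14/3$, the far-field pattern of one realization at one frequency almost surely determines that realization, among all media satisfying Assumption \ref{as} with $\alpha>5/6$.
\end{remark}

\section{Conclusion}\label{sec:con}

We have shown that Lipschitz regularity is not needed in electromagnetic scattering by isotropic media. Unique continuation and well-posedness hold for H\"older exponents above $1/2$. For exponents above $5/6$, the far-field pattern at one frequency determines the permittivity and the permeability, without any smallness or sign condition on the contrast.

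We do not claim that $5/6$ is optimal. The proof of Lemma \ref{lm:Born} works for $\alpha>3/4$, and the stronger restriction is needed for the gain of regularity in Step 1. The inverse problem for $\alpha\le5/6$ is not settled here. Other natural questions are the recovery of the boundary values assumed in Theorem \ref{tm:main}(ii), and a stability estimate for H\"older media.

\end{document}
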